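\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\X}{\mathsf{X}}\newcommand{\Y}{\mathsf{Y}}\newcommand{\Z}{\mathsf{Z}}
\newcommand{\V}{\mathsf{V}}\newcommand{\W}{\mathsf{W}}\newcommand{\B}{\mathsf{B}}
\newcommand{\Yo}{\mathsf{Y}^\circ}
\newcommand{\D}[1]{\mathsf{D}_{#1}(\sigma)}
\newcommand{\C}{\mathbb{C}}\newcommand{\Gm}{\mathbb{G}_m}\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\sA}{\mathcal{A}}\newcommand{\sE}{\mathcal{E}}\newcommand{\sF}{\mathcal{F}}
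\newcommand{\sG}{\mathcal{G}}\newcommand{\sJ}{\mathcal{J}}\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}\newcommand{\sS}{\mathcal{S}}\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\Lie}{\operatorname{Lie}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dbar}{\overline\partial}

\begin{document}
\title{Four-dimensional symplectic leaves\\ and Bondal's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bondal conjectured that the rank $\le 2k$ locus of a Fano Poisson manifold has dimension $\ge 2k+1$. We prove that if a Fano Poisson manifold, of any dimension, has a four-dimensional symplectic leaf, then its rank $\le 2$ locus has dimension at least three. It follows that Bondal's conjecture holds for all Fano manifolds of dimension at most nine. The proof divides the symplectic foliation of a minimal Poisson subvariety into an algebraic and a transcendental part, and studies the algebraic groups that the modular vector field generates on the latter.
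\end{abstract}

\tableofcontents

\section{Introduction}

A holomorphic Poisson structure $\sigma$ on a complex manifold $\X$ partitions it into symplectic leaves. The leaves of dimension at most $2k$ make up a closed subvariety, the \defn{degeneracy locus}
$$
\D{2k}=\{x\in\X \mid \operatorname{rank}\sigma_x\le 2k\}.
$$
For a general bivector field on an $n$-fold, one expects this locus to have codimension $\binom{n-2k}{2}$, so that the loci of small rank are empty when $n$ is large. Bondal predicted that the Jacobi identity changes this picture completely:

\begin{conjecture}[\cite{Bondal}]\label{con:bondal}
If $(\X,\sigma)$ is a connected Fano Poisson manifold and $0\le 2k<\dim\X$, then $\D{2k}$ has a component of dimension $\ge 2k+1$.
\end{conjecture}

The published cases of the conjecture concern the top of the stratification. They are due to Polishchuk and Beauville, to Gualtieri and Pym, and to Druel, Pereira, Pym and Touzet, respectively:

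\begin{theorem}\label{thm:known}
Conjecture~\ref{con:bondal} holds for $\D{2k}$ in each of the following cases:
\begin{enumerate}
\item the generic rank of $\sigma$ is at most $2k+2$ \cite{Polishchuk,Beauville};
\item $\dim\X=2k+4$ \cite{GP};
\item $\dim\X=2k+5$ \cite{DPPT}.
\end{enumerate}
\end{theorem}

Together, these results settle the conjecture up to dimension five; see also \cite{Aza} for a dichotomy between consecutive loci. In this paper, we work at the bottom of the stratification, where the codimension is arbitrarily large:

\begin{theorem}\label{thm:main}
Let $(\X,\sigma)$ be a projective Poisson variety that carries an ample invertible Poisson module, for example a Fano Poisson manifold. Let $k=0$ or $1$. If $\sigma$ has a symplectic leaf of dimension $2k+2$, then $\D{2k}$ has a component of dimension $\ge 2k+1$.
\end{theorem}

The substance of the theorem is the case $k=1$. The case $k=0$ is much easier, and we include it for the application below. If there is no leaf of dimension $2k+2$, then $\D{2k}=\D{2k+2}$. So on every Fano manifold, the two lowest cases of the conjecture follow from the case $k=2$, and we obtain

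\begin{corollary}\label{cor:nine}
Bondal's conjecture holds for Fano manifolds of dimension at most nine.
\end{corollary}

Following \cite{GP}, we begin by passing to a minimal Poisson subvariety $\Y$ that is not contained in $\D{2k}$. If the residue of the Poisson module vanishes on $\Y$, then Bott's vanishing theorem \cite{Bott} gives the result. The difficult case is the one in which the residue vanishes nowhere. Druel, Pereira, Pym and Touzet \cite{DPPT} showed how to proceed when the foliation of $\Y$ carries a closed positive current, and in their situation such a current is easy to write down. In ours, the leaves may have any codimension in $\Y$, and no current is in sight.

We therefore consider the algebraic part $\sA$ of the symplectic foliation. When $\sA$ has degree zero, we construct a current by solving a sequence of $\dbar$-equations on a single leaf. Otherwise, we use the Poisson structure to make commutative algebraic groups act on the space of leaves of $\sA$. We show that a linear group forces the degeneracy locus to be large, while an abelian variety allows us to recover a vanishing theorem of Bott's type by averaging.

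The paper is organized as follows. Section~\ref{sec:strata} reduces the theorem to the non-existence of certain ``thin strata''. Section~\ref{sec:alg} introduces the algebraic part, and Section~\ref{sec:sym} studies the groups acting on its leaf space. In Section~\ref{sec:zero}, we treat algebraic parts of degree zero, for strata of any rank. Sections~\ref{sec:lag} and~\ref{sec:one} deal with the two cases that remain in rank four, and Section~\ref{sec:fano} completes the proofs.

\begin{remark}
We do not prove the whole of Conjecture~\ref{con:bondal}. In particular, in dimension ten or more we do not exclude the possibility that $\D{4}=\D{2}$ and that both have dimension $\le 2$.\qed
\end{remark}

\noindent\emph{Notation}: Varieties are irreducible and defined over $\C$, and $\dim\varnothing=-1$. We identify a foliation with its tangent sheaf, and write $K_\sJ$ for the canonical class of a foliation $\sJ$. Degrees and slopes of sheaves refer to the given ample line bundle.

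\section{Poisson modules and thin strata}\label{sec:strata}

Let $\sL$ be an ample invertible Poisson module on a projective Poisson variety. On a Fano manifold, the anticanonical bundle is such a module. Passing to a power, we assume that $\sL$ is very ample. The module structure amounts to a $\Gm$-invariant Poisson structure, lifting $\sigma$, on the complement $\mathsf{C}$ of the zero section in $\sL^\vee$; see \cite{Polishchuk,GP}.

A local trivialization $s$ of $\sL$ is a function on $\mathsf{C}$. The Hamiltonian vector field of $\log s$ projects to a Poisson vector field $X_s$, the connection vector field of $s$. By a \defn{connection field} we mean a $\C$-linear combination of the fields $X_s$. The difference $X_s-X_{s'}$ is the Hamiltonian vector field of $\log(s/s')$. We call a closed subset \defn{invariant} if all connection fields are tangent to it. Degeneracy loci are invariant, as are the components and the singular locus of an invariant set \cite[\S3]{GP}.

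\begin{definition}
A \defn{thin stratum of rank $r>0$} is a normal projective Poisson variety $\Y$, with a very ample invertible Poisson module $\sL$ and an invariant closed subset $\B$, such that
\begin{enumerate}
\item $\Yo=\Y\setminus\B$ is smooth, and $\sigma$ has constant rank $r$ on it;
\item the only invariant closed subsets of $\Yo$ are $\varnothing$ and $\Yo$;
\item $\dim\B\le r-2$.
\end{enumerate}
We refer to the second condition as \defn{minimality}.
\end{definition}

\begin{lemma}\label{lem:reduce}
If $\sigma$ has a leaf of dimension $2k+2$ and $\dim\D{2k}\le 2k$, then there is a thin stratum of rank $2k+2$.
\end{lemma}

\begin{proof}
Among the invariant subvarieties of $\D{2k+2}$ that do not lie in $\D{2k}$, choose a minimal one. It is smooth away from $\D{2k}$. Let $\Y$ be its normalization and $\B$ the preimage of $\D{2k}$. The Poisson structure and the module extend across $\B$, which has codimension at least two.
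\end{proof}

Until Section~\ref{sec:fano}, we fix a thin stratum $\Y$ of rank $r$. We may replace it by its normalization in a finite \'etale cover of $\Yo$, which is again a thin stratum. Let $\sF$ be the symplectic foliation and $\omega$ the Fubini--Study form.

\begin{lemma}\label{lem:bott}
There is no holomorphic connection on $\sL|_{\Yo}$ along $\sF$.
\end{lemma}

\begin{proof}
This is Bott's argument. Such a connection extends to a smooth $(1,0)$-connection whose $(1,1)$-curvature lies in the ideal generated by the conormal bundle of $\sF$. Hence $\omega^{\dim\Y-r+1}$ is $\dbar$-exact on $\Yo$. But a general linear section of codimension $r-1$ is a compact subvariety of $\Yo$ on which this form has positive integral.
\end{proof}

Let $\sE$ be the tangent sheaf of the symplectic foliation of $\mathsf{C}$, viewed as a subsheaf of the Atiyah algebroid of $\sL|_{\Yo}$, and let $\Omega$ be its symplectic form. The locus where $X_s$ is tangent to $\sF$ is invariant. If it were all of $\Yo$, then $\sE$ would map isomorphically to $\sF$, contrary to the lemma. So this locus is empty. In other words, the residue of \cite{GP} vanishes nowhere.

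It follows that $\sE$ is a bundle of rank $r+2$ containing the Euler field $e$. The quotient $\sG=\sE/\sO e$ is the regular foliation of rank $r+1$ spanned by the connection fields. Let $q$ be its codimension. We have $\deg\sF=\deg\sG=0$, and $\B$ has codimension at least three. The contraction
$$
\alpha=\Omega(e,\cdot)
$$
is a closed one-form on the leaves of $\sG$, with kernel $\sF$. For a one-form $\theta$ on $\sE$, define $\xi_\theta\in\sE$ by $\Omega(\cdot,\xi_\theta)=\theta$. We choose signs so that $X_s$ is the projection of $\xi_{d\log s}$. Then
\begin{equation}\label{eq:skew}
\alpha(X_s)=1\qquad\text{and}\qquad \xi_\theta(\log s)=-\theta(X_s)\quad\text{for }\theta\in\sG^\vee .
\end{equation}
The class $z$ of $X_s$ in $\sT_{\Yo}/\sF$ does not depend on $s$.

If $\vartheta$ is the Chern connection form on $\mathsf{C}$, then $\vartheta\wedge\alpha-\Omega$ descends to $\Yo$. A constant multiple of it is a smooth section $\eta$ of $\Lambda^2\sG^\vee$ satisfying
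\begin{equation}\label{eq:twist}
\dbar\eta=\omega\wedge\alpha
\end{equation}
as $(0,1)$-forms with values in $\Lambda^2\sG^\vee$.

\section{The algebraic part of the symplectic foliation}\label{sec:alg}

A foliation is \defn{purely transcendental} if no positive-dimensional subvariety through a very general point is tangent to it. Every foliation is the pullback of a purely transcendental one under a rational map with connected fibres. The foliation by these fibres is its \defn{algebraic part}.

We write $\sA$ for the algebraic part of $\sF$, and $a$ for its rank. Let $\pi:\Y\dashrightarrow\Z$ be the corresponding map, and put $K=\C(\Z)$. We choose $\Z$ smooth and projective, and such that every prime divisor of $\Y$ dominates either $\Z$ or a divisor in $\Z$. The foliations $\sF$ and $\sG$ are pulled back from foliations $\sF_\Z$ and $\sG_\Z$. The objects $\alpha$ and $z$ are constant along the fibres, so they also descend rationally to $\Z$. Let $\widetilde\Y$ be the normalized graph of $\pi$, with its projection $\mu:\widetilde\Y\to\Y$, and let $\V$ be the generic fibre of $\widetilde\Y\to\Z$.

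\subsection{Degrees}

We use the following theorem of Campana and P\u aun \cite{CP}, which extends work of Miyaoka and Bogomolov--McQuillan. A foliation with positive minimal slope, with respect to some movable curve class, has algebraic leaves. Consequently, a purely transcendental foliation on a projective manifold has pseudoeffective canonical class.

\begin{lemma}\label{lem:degree}
Let $\Y\dashrightarrow\Z'$ be a dominant map with vertical foliation $\sA'$, and let $\sJ$ be the pullback of a purely transcendental foliation $\sJ'$. Then $\deg(\sJ/\sA')\le0$. If equality holds, then $\det(\sJ/\sA')^\vee$ has a flat hermitian metric on $\Yo$, which is pulled back from a singular metric on $K_{\sJ'}$.
\end{lemma}

\begin{proof}
Choose the model $\Z'$ as above, and give $K_{\sJ'}$ a singular metric with plurisubharmonic weights. Its pullback maps to $\det(\sJ/\sA')^\vee$ outside a set of codimension two. So the latter bundle inherits a metric whose curvature is a positive current on $\Yo$. The mass of this current is the degree, and the current vanishes if the degree does.
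\end{proof}

In particular, $\deg\sA\ge0$.

\subsection{Connection fields along exceptional divisors}

A vector field on $\Y$ will usually acquire poles on $\widetilde\Y$. For connection fields, transcendence prevents this:

\begin{lemma}\label{lem:lift}
Let $\Delta\subset\widetilde\Y$ be a $\mu$-exceptional prime divisor, whose image $\Z_0\subset\Z$ is either $\Z$ or a divisor. Suppose that $z$ is regular at the general point of $\Z_0$, and that $\Z_0$ is not covered by rational curves tangent to $\sF_\Z$. Then every connection field defined at the general point of $\mu(\Delta)$ is regular along $\Delta$ and tangent to it. In particular, $\mu(\Delta)\subset\B$.
\end{lemma}

\begin{proof}
Let $X$ be such a field, and let $R$ be the coordinate ring of an affine open set that meets $\mu(\Delta)$ and on which $X$ is defined. Let $w$ be the valuation of $\Delta$, with uniformizer $x$. The graded ring $\operatorname{gr}_wR\subset\C(\Delta)[x]$ has fraction field $\C(\Delta)(x)$. Let $-m$ be the minimum of $w(Xg)-w(g)$ over non-zero $g\in\C(\Y)$. We must show that $m\le0$.

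Suppose that $m>0$. Then $X$ induces a non-zero derivation $\overline X$ of degree $-m$. It preserves the non-negatively graded ring $\operatorname{gr}_wR$, so it is locally nilpotent there and kills the functions on $\mu(\Delta)$. In particular, its trajectories are rational curves.

Let $\theta$ be a one-form on $\Z$ that is conormal to $\sF_\Z$ and regular along $\Z_0$. The function $\theta(X)=\theta(z)\alpha(X)$ is regular along $\Delta$, so $\theta(\overline X)=0$. Thus the trajectories project to rational curves in $\Z_0$ that are tangent to $\sF_\Z$. By hypothesis, these projections are constant, so $\overline X$ kills $\C(\Z_0)$.

Since $\Delta$ is finite over its image in $\mu(\Delta)\times\Z_0$, the derivation $\overline X$ kills $\C(\Delta)$. Hence $\overline X=cx^{1-m}\partial_x$. Local nilpotence forces $m$ to divide every degree that occurs in $\operatorname{gr}_wR$, so $m=1$. Then $X$ is regular along $\Delta$ and transverse to it. This is impossible, because its flow preserves the exceptional locus of $\mu$.

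Finally, $\mu(\Delta)$ is a proper invariant subvariety, so it lies in $\B$.
\end{proof}

The lemma applies whenever $\Z_0=\Z$. Therefore
\begin{equation}\label{eq:regular}
X_s(f)\text{ is regular on }\V\cap\{s\ne0\}\qquad\text{for }f\in K\text{ and }s\in \mathsf{H}^0(\Y,\sL).
\end{equation}

\section{Symmetries of the transcendental part}\label{sec:sym}

Let $\Z'\dashrightarrow\Z$ be dominant and generically finite. A \defn{symmetry} of $\Z'$ is a birational transformation that preserves the pullbacks of $\sF_\Z$ and $z$. A rational vector field in $\sG_{\Z'}$ on which $\alpha$ is constant is an infinitesimal symmetry, because $\alpha$ is closed.

\subsection{Integrating rational vector fields}

We say that a rational vector field $\zeta$ \defn{generates} a connected commutative algebraic group $H$ if $H$ acts faithfully on a smooth projective model, $\zeta$ lies in $\Lie H$, and the flow of $\zeta$ is Zariski dense in $H$. If $H$ is not linear, there is then a holomorphic one-form $b$ such that $b(\zeta)$ is a non-zero constant. This follows from the theorem of Nishi and Matsumura \cite{Brion}, by which the homomorphism from $H$ to the Albanese variety has linear kernel.

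\begin{lemma}\label{lem:complete}
Let $\Y'$ be a normal projective variety, and let $K'\subset\C(\Y')$ be a subfield containing $\C$. Suppose that a derivation $\zeta$ of $K'$ preserves $\sO_{\Y',P}\cap K'$ for every prime divisor $P\subset\Y'$. Then $\zeta$ generates an algebraic group.
\end{lemma}

\begin{proof}
Choose a smooth projective model $\Z'$ of $K'$, of dimension $n$, such that every prime divisor of $\Y'$ dominates $\Z'$ or a divisor. Let $N$ be the polar divisor of $\zeta$, let $\mathsf{U}=\Z'\setminus N$, and let $A$ be ample. No divisor of $\Y'$ dominates a component of $N$. So a rational function in $\mathsf{H}^0(\mathsf{U},kA)$ has poles on $\Y'$ bounded by $k$ times a fixed Cartier divisor, and its order of pole along $N$ is at most $ck$ for a fixed integer $c$. That is,
$$
\mathsf{H}^0(\mathsf{U},kA)=\mathsf{H}^0(\Z',k(A+cN)).
$$
Let $v$ be the volume of $A+cN$, and fix a small $\varepsilon>0$. By Fujita's approximation theorem \cite[\S11.4]{Laz}, after passing to a multiple we may assume that $\mathsf{H}^0(\mathsf{U},A)$ maps $\Z'$ birationally onto a variety $\Z_A$ of degree $\delta>(1-\varepsilon)v$.

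The inclusion and the map $\phi_t=\exp(t\zeta)$ are two embeddings $K'\to K'((t))$. They define a point of $\Z_A\times\Z_A$; let $\Gamma$ be its closure over $\C((t))$. Since $\phi_t$ is an automorphism of $\mathsf{U}\times\operatorname{Spec}\C[t]/(t^m)$, we may form the module
$$
M_k=\varprojlim_m \mathsf{H}^0\big(\mathsf{U}\times\operatorname{Spec}\C[t]/(t^m),\ kA+\phi_t^*(kA)\big).
$$
It is complete and torsion-free, and $M_k/tM_k$ embeds in $\mathsf{H}^0(\mathsf{U},2kA)$. The part of bidegree $(k,k)$ of the coordinate ring of $\Gamma$ embeds in $M_k[t^{-1}]$. Hence $\Gamma$ has dimension $n$ and degree at most $2^nv$. If $d_1,d_2$ are the degrees of its two projections, the Khovanskii--Teissier inequality gives
$$
(d_1^{1/n}+d_2^{1/n})^n\,\delta\le 2^nv .
$$
For small $\varepsilon$, this forces $d_1=d_2=1$. So $\phi_t$ is a birational map over $\C((t))$.

Let $H_0$ be the smallest complex subvariety of the Chow variety of $\Z_A\times\Z_A$ that contains $\Gamma$. The pair $(\phi_s,\phi_t)$ is dense in $H_0\times H_0$, and $\phi_s\phi_t=\phi_{s+t}$. So composition is a commutative birational group law on $H_0$. Weil's theorem \cite{Weil}, followed by equivariant completion and resolution, gives an algebraic group $H$ acting on a smooth projective model. Finally, $\zeta=\phi_t^{-1}\partial_t\phi_t$ lies in $\Lie H\otimes\C((t))$, and hence in $\Lie H$.
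\end{proof}

\subsection{Linear groups}

\begin{proposition}\label{prop:linear}
Suppose that a connected commutative linear group $\Gamma$ of dimension $l>0$ acts faithfully by symmetries on a generically finite cover $\Z'$ of $\Z$. Then $\dim\B\ge a+l$.
\end{proposition}

\begin{proof}
Let $\mathfrak k\subset\Lie\Gamma$ consist of the fields tangent to $\sF_{\Z'}$. By transcendence, $\mathfrak k$ contains the Lie algebra of no positive-dimensional algebraic subgroup.

Choose a $\C$-basis of the space spanned by $z$ and $\Lie\Gamma/\mathfrak k$. Its elements are multivalued algebraic sections of $\sT_{\Yo}/\sF$, and they are preserved by the flows of the connection fields. Their branch loci and polar loci are therefore invariant, and so empty. The coefficients of a minimal linear relation among them would be constant along $\sG$, hence constant. So they are generically independent, and then independent everywhere, again by minimality.

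In particular, the generic stabilizer has its Lie algebra in $\mathfrak k$. It is therefore finite, and in fact trivial, since $\Gamma$ is commutative and acts faithfully. Hence $\Z'$ is birational to a product $\Z^+\times\Gamma$. Let $x$ be the projection to $\Gamma$.

Let $\Y'$ be the normalization of $\Y$ in $\C(\Y)\otimes_K\C(\Z')$, and let $\B'$ be the preimage of $\B$. Let $\sG^+$ be the foliation on $\Y'$ spanned by $\sG$ and $\Lie\Gamma$. Projecting our basis linearly onto $\Lie\Gamma/\mathfrak k$, we obtain a closed one-form $\theta$ on the leaves of $\sG^+$, which has values in $\Lie\Gamma/\mathfrak k$ and vanishes on $\sF$. Away from $\B'$, it is locally the restriction of a regular one-form. Working modulo $\mathfrak k$, we have
$$
\theta=x^{-1}dx+\beta,
$$
where $\beta$ is closed and horizontal, and hence is pulled back from $\Z^+$.

Suppose that $\dim\B<a+l$. A general complete intersection $\W\subset\Y'$ of codimension $a+l$ then misses $\B'$, and it is generically finite over $\Z^+$, say of degree $m$. Put $x'=x^m/\mathrm{Nm}_{\W/\Z^+}(x)$, using the group law of $\Gamma$. Then
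$$
x'^{-1}dx'=m\theta-\Tr_{\W/\Z^+}\theta .
$$
Since $\W$ is complete, the trace is regular in codimension one on every smooth projective model of $\Z^+$. So the left side is regular on $\sG^+$ along every prime divisor $P\subset\Y'$.

By minimality, $\sG$ contains a vector field transverse to $P$. Suppose that the map $x'$ were not regular along $P$, and evaluate $x'^{-1}dx'$ on this field. The result has a pole, whose leading coefficient is either in the Lie algebra of the unipotent part of $\Gamma$ or proportional to a cocharacter. Such a coefficient is non-zero modulo $\mathfrak k$, which is a contradiction.

Thus $x'$ is a map from a normal projective variety to an affine variety which is regular in codimension one, so it is constant. But it is not constant on the orbits of $\Gamma$.
\end{proof}

\begin{corollary}\label{cor:linear}
Let $\zeta\neq0$ be a rational vector field tangent to $\sF_{\Z'}$ and to a fibration of $\Z'$. If $\zeta$ generates a linear group on the geometric generic fibre, then $\dim\B\ge a+2$.
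\end{corollary}

\begin{proof}
After a further finite extension, we may write
$$
\zeta=\sum_{i=1}^s\lambda_ix_i\partial_{x_i}\quad\text{or}\quad\zeta=\sum_{i=1}^s\lambda_ix_i\partial_{x_i}+\partial_p
$$
on $\C(\Z')=K_0(x)$ or $K_0(x,p)$, respectively. Here $K_0$ is the field of first integrals, and the $\lambda_i\in K_0$ are linearly independent over $\mathbb Q$. There are at least two variables, by transcendence.

If $s=1$, divide $\zeta$ by $\lambda_1$ and rescale $p$. The resulting field generates a group $\Gm\times\Ga$ of symmetries.

If $s\ge2$, consider the vector fields with coefficients in $K_0[x^{\pm1},p]$. On them, $[\zeta,\cdot]$ is $K_0$-linear and locally finite, and its generalized eigenspaces are the weight spaces of the torus $\Gm^s$. So the torus preserves every subspace that $\zeta$ preserves. The same holds for pairs $(v,c)$ of a vector field and a function. Applying this to the space of pairs with $v\equiv cz$ modulo $\sF_{\Z'}$, we see that the torus acts by symmetries.

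In both cases, Proposition~\ref{prop:linear} applies with $l\ge2$.
\end{proof}

\subsection{Abelian varieties}

The next lemma is a form of Bott's argument with several points at once.

\begin{lemma}\label{lem:abelian}
Suppose that $a<r$, and that a vector field $\zeta\in\sG_{\Z'}$ with $\alpha(\zeta)=1$ generates an abelian variety $H$. Then $\dim\B\ge a$.
\end{lemma}

\begin{proof}
If not, a general linear section of codimension $a$ misses $\B$. After base change and resolution, we obtain a projective manifold $\W$ with a generically finite morphism to its image in $\Yo$, and a dominant, generically finite map $\pi:\W\dashrightarrow\Z'$. Put $n=\dim\Z=q+r+1-a$, so that $n\ge q+2$. Let $\Gamma$ be a smooth projective model of a component of
$$
\{(y,h_1,\dots,h_n,w_1,\dots,w_n)\in\Z'\times H^n\times\W^n\mid \pi(w_i)=h_iy\}
$$
that dominates $\Z'\times H^n$. Write an invariant volume form on $H$ as $\nu=\ell\wedge\beta$, where $\ell(\zeta)=1$ and $\beta$ is the product of a basis of the one-forms that annihilate $\zeta$. A subscript $i$ will denote pullback by $h_i$ or $w_i$. The integral
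$$
I=\int_\Gamma\ \bigwedge_{i=1}^n\omega_i\wedge\ell_i\wedge\beta_i\wedge\overline\nu_i
$$
is non-zero. Indeed, on a general fibre of $\Gamma\to H^n$, each $\omega_i$ is semipositive and generically positive.

Extend $\alpha$ and $\eta$ to smooth forms of types $(1,0)$ and $(2,0)$ on $\Yo$. By Stokes' theorem, $I$ does not change when we replace each $\omega_i\wedge\ell_i$ by
$$
\gamma_i=\omega_i\wedge\ell_i-\dbar\eta_i .
$$
By \eqref{eq:twist}, $\gamma_i$ lies in the ideal generated by $\ell_i-\alpha_i$ and the conormal space of $\sG$ at $w_i$.

Now work at a general point of $\Gamma$, and let $J$ be the conormal space of $\sF_{\Z'}$ at $y$. It has dimension $q+1$. Since $H$ preserves $\sF_{\Z'}$, a covector $\theta$ conormal to $\sF_{\Z'}$ at $h_iy$ pulls back to $\theta(\zeta)\ell_i$ modulo $J$ and the factors of $\beta_i$. Hence $\gamma_i\wedge\beta_i$ lies in the ideal generated by $J$. A product of $n\ge q+2$ such forms vanishes, so $I=0$. This is a contradiction.
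\end{proof}

\begin{proposition}\label{prop:fixed}
If $0<a<r$ and $a\le3$, then $\dim\B\ge a$.
\end{proposition}

\begin{proof}
We first show that the preimage of $\B$ in $\V$ contains a divisor. Otherwise, general complete intersection curves in the fibres of $\pi$ map into $\Yo$. Choose a family of them over a small disc which is tangent to $\sG_\Z$, and on which $\alpha=dt$. On the total space, $\eta$ has the form $\kappa\wedge dt$. So \eqref{eq:twist} gives $\omega=\dbar\kappa$ on each curve, which is absurd.

Suppose now that $\dim\B\le a-1$. Then there is an exceptional divisor $\Delta\subset\widetilde\Y$ that is finite and surjective over $\B_1\times\Z$, where $\B_1$ is a component of $\B$ of dimension $a-1$. By Lemma~\ref{lem:lift}, the connection fields preserve the valuation ideals of $\Delta$. Blow up the centre of this valuation on $\Y$ and normalize, and repeat. After finitely many steps, the centre is a divisor \cite[Lemma 2.45]{KM}. At each step, the connection fields lift to the blowup and to its relatively ample line bundle. We obtain a normal projective model $\overline\Delta\to\B_1$ of $\Delta$ on which they are regular, and on which they act on a relatively ample line bundle.

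Let $p\in\B_1$ be general, and let $\Phi$ be a component of the fibre over $p$. It is generically finite over $\Z$. A connection field that vanishes at $p$ generates a linear group of symmetries of $\Phi$. By Proposition~\ref{prop:linear}, this group is trivial, so the field vanishes on $\Phi$. In particular, $\alpha$ is zero on it.

It follows that $X_s(p)$ is not in the image of $\sigma$. As $\dim\B_1\le2$, the Poisson structure must vanish on $\B_1$. So the Hamiltonian fields vanish at $p$, and therefore on $\overline\Delta$. The fields $X_s$ thus glue to a global vector field on $\overline\Delta$, which generates an algebraic group.

By \eqref{eq:regular}, this field sends $K$ to regular functions on a complete $K$-variety. It therefore preserves the algebraic closure $\C(\Z')$ of $K$ in $\C(\Delta)$. We obtain a vector field $\zeta\in\sG_{\Z'}$ with $\alpha(\zeta)=1$ that generates an algebraic group. This group is an abelian variety by Proposition~\ref{prop:linear}, contradicting Lemma~\ref{lem:abelian}.
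\end{proof}

\section{Algebraic parts of degree zero}\label{sec:zero}

In this section, the rank $r$ is arbitrary. We prove the following

\begin{theorem}\label{thm:zero}
The algebraic part of a thin stratum has positive degree.
\end{theorem}

The idea of using a closed positive current comes from \cite{DPPT}; our task is to construct one. Suppose that $\deg\sA=0$, and let $\sA'$ be the algebraic part of $\sG$. The sheaf $(\sA'\cap\sF)/\sA$ has degree $\le0$ by Lemma~\ref{lem:degree}, and $\alpha$ embeds $\sA'/(\sA'\cap\sF)$ in $\sO$. Hence $\deg\sA'\le0$, and we are in the case of equality of Lemma~\ref{lem:degree} for $\sG/\sA'$.

Let $\varpi:\Y\dashrightarrow\Z'$ be the quotient by $\sA'$, and let $\sG'$ be the induced purely transcendental foliation. The metric of the lemma is a volume form $dV$ on the leaves of $\sG'$. Locally on $\Yo$ we have $\varpi^*dV=|\theta|^2$, where $\theta$ generates $\det(\sG/\sA')^\vee\subset\Lambda^\bullet\sG^\vee$. Let $\mathsf{U}\subset\Z'$ be the Zariski open set where $\sG'$ is regular and the metric is flat. Then $\varpi$ is a morphism to $\mathsf{U}$ outside a set $\Sigma\subset\Yo$ of codimension $\geq 2$.

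Choose a very general leaf $N$ of $\sG$. It meets $\Sigma$ in codimension $\ge2$, and $N\setminus\Sigma$ maps into a leaf $\Lambda\subset\mathsf{U}$ that contains very general points of $\Z'$. Let $A$ be very ample on $\Z'$, with Fubini--Study form $\omega_A$. We say that $u$ is $c\,\omega_A$-psh if $dd^cu\ge-c\,\omega_A$ and $u\not\equiv-\infty$. Here $dd^c$ is normalized so that $\log|s|^2$ is $\omega_A$-psh for a section $s$ of $A$.

\subsection{Integrable weights on a leaf}

The first lemma adapts the method of Angehrn and Siu \cite{AS} for cutting down a non-integrability locus. We assume that $\dim\Lambda>0$, since Lemma~\ref{lem:weight} is trivial otherwise.

\begin{lemma}\label{lem:pole}
For every $\varepsilon>0$ and every non-empty open set in $\Lambda$, there are a point $y$ of this set and an $\varepsilon\omega_A$-psh function $\psi\le0$ on $\Lambda$ such that $y$ is an isolated point of the locus where $e^{-\psi}$ is not locally integrable.
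\end{lemma}

\begin{proof}
Let $C\subset\Lambda$ be a germ of a submanifold of dimension $n>0$ at a very general point. Its Zariski closure has dimension $>n$. By counting constants, there is a section $s$ of $A^k$, not identically zero on $C$, whose restriction vanishes to order at least $m$ at the given point, with $m/k$ as large as we please.

Taking $C=\Lambda$ first, we find a function $\psi$ with analytic singularities and arbitrarily small negative curvature, whose integrability threshold at a very general point is one. Suppose that its non-integrability locus has dimension $n>0$ there. Move to a very general point $y$ of a component $C$ of that dimension. On a log resolution, some divisor $E$ that computes the threshold maps submersively onto $C$ over $y$. Let $b$ be its log discrepancy. Choose $s$ as above, and put
$$
\psi'=\max\Big\{(1+\delta)\psi,\ (1-\delta')\psi+\tfrac{n+1}{m}\log|s|^2\Big\}.
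$$
Here $\delta$ is so small that $(1+\delta)\psi$ has the same non-integrability locus as $\psi$ near $y$. We then take $m\ge n/(\delta b)$ and $0<\delta'\le1/(mb)$.

Consider the monomial valuation with weight $1$ on $E$ and weight $1/m$ on coordinates along $C$. It has log discrepancy $b+n/m$, and both entries of the maximum have at least this order. So $e^{-\psi'}$ is not integrable at $y$. On the other hand, it is integrable near $y$ outside $C\cap\{s=0\}$. Rescale $\psi'$ to have threshold one, and repeat. Each step lowers $n$, at an arbitrarily small cost in curvature.
\end{proof}

\begin{lemma}\label{lem:weight}
For every $c>0$, there is a $c\,\omega_A$-psh function $u$ on $\Lambda$ such that $\int_\Lambda e^u\,dV<\infty$.
\end{lemma}

\begin{proof}
Suppose that we have such a function $u$, with analytic singularities, for some value of $c$, and let $0\le t<1/c$. To start the process, take $t=0$, in which case no $u$ is needed. Choose $\psi$ as in Lemma~\ref{lem:pole}, with $tc+\varepsilon<1$ and with $u$ bounded near $y$. The metric $|\cdot|^2e^{-tu-\psi}$ on $A|_\Lambda$ has strictly positive curvature. Moreover, $\Lambda$ inherits a complete K\"ahler metric from $\mathsf{U}$.

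We may therefore solve the $\dbar$-equation with $L^2$ estimates \cite[Th\'eor\`eme 5.1]{Demailly}. Correcting a local section cut off near $y$, we obtain a non-zero holomorphic section $s$ of $K_\Lambda\otimes A$ with $\int|s|^2e^{-tu}<\infty$. Write $|s|^2=e^v\,dV$. As $dV$ is flat, $v$ is $\omega_A$-psh. H\"older's inequality gives
$$
\int e^{v/(1+t)}dV\le\Big(\int e^{v-tu}dV\Big)^{\frac1{1+t}}\Big(\int e^udV\Big)^{\frac t{1+t}}<\infty .
$$
So $v/(1+t)$ is a solution for the constant $1/(1+t)$. Taking $t=1/c-1/2$ increases $1/c$ by $1/2$ at each step.
\end{proof}

\subsection{An invariant current}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
The map $\varpi$ is given by sections $a_i$ of some $\sL^l$. With $u$ as in Lemma~\ref{lem:weight}, the function $u\circ\varpi+c\log\sum|a_i|^2$ is $\varepsilon\omega$-psh on $N\setminus\Sigma$, where $\varepsilon=cl$. It extends to $N$, and we denote it again by $u$. Since the fibres of $\varpi$ have bounded degree,
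$$
\int_Ne^u\,\|\theta\|^2\,\omega^{r+1}<\infty .
$$
By minimality, every leaf of $\sG$ is Zariski dense, so $\theta$ does not vanish identically on any plaque. Each point of $\Yo$ is thus the centre of a small disc in its plaque on whose boundary $\theta\ne0$. Applying the sub-mean value inequality on nearby discs, we see that the positive current $T_\varepsilon=e^u[N]$ has locally finite mass on $\Yo$. If $\varphi$ is a local potential for $\omega$, then $dd^c(e^{\varepsilon\varphi}T_\varepsilon)\ge0$.

By a theorem of Alessandrini and Bassanelli \cite{AB}, a positive current of bidimension $(p,p)$ with $dd^c\ge0$ has locally finite mass near an analytic set of dimension $\le p-3$, and its extension by zero still has $dd^c\ge0$. This applies to $\B$, with $p=r+1$. We normalize $T_\varepsilon$ to have mass one.

Almost every linear subspace of codimension $r-1$ misses $\B$. By averaging such subspaces, we write $\omega^{r-1}$ as a countable convex combination of smooth closed positive forms $\Theta$, each cohomologous to $\omega^{r-1}$ and vanishing near $\B$. For each of them, Stokes' theorem gives
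$$
\int_Ne^u\,du\wedge d^cu\wedge\omega\wedge\Theta\le\varepsilon\int_Ne^u\,\omega^2\wedge\Theta .
$$
Summing, and using the Cauchy--Schwarz inequality, we find that $dT_\varepsilon$ has mass $O(\sqrt\varepsilon)$ on $\Yo$.

Let $T$ be a limit of the currents $T_\varepsilon$ on projective space as $\varepsilon\to0$. Then $dd^cT\ge0$, so $dd^cT=0$ by compactness. Hence $\langle T,\omega^2\wedge\Theta\rangle=1$. So $T|_{\Yo}$ is a non-zero closed positive current directed by $\sG$. Since $\alpha$ is closed on the leaves, \eqref{eq:twist} gives
$$
\langle T,\omega\wedge\alpha\wedge\overline\alpha\wedge\Theta\rangle=\langle T,\dbar(\eta\wedge\overline\alpha\wedge\Theta)\rangle=0
$$
for every $\Theta$. Summing again, we see that $T|_{\Yo}$ annihilates $i\alpha\wedge\overline\alpha\wedge\omega^r$. But this is a positive volume form on every leaf.
\end{proof}

\section{Lagrangian algebraic parts}\label{sec:lag}

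\begin{theorem}\label{thm:lag}
The algebraic part of a thin stratum of rank four is not Lagrangian.
\end{theorem}

Throughout this section, we suppose that $r=4$ and that $\sA$ is Lagrangian. Thus $a=2$ and $\dim\B\le2$. The fields $\xi_\theta$, for $\theta$ a rational section of $\sG_\Z^\vee$, are then tangent to the cone over $\V$. They form a three-dimensional $K$-vector space $\mathfrak g$, which contains $e$ and spans the tangent space at a general point of the cone. They commute, because $\{K,K\}=0$.

\subsection{A group action on the fibres}

The inverse of the volume form $\Omega^3$ trivializes $\det\sG$. Since no divisor of $\Y$ is invariant, the conormal sheaf of $\sG$ is the pullback of that of $\sG_\Z$ in codimension one. So on a resolution $\widehat\Y$ of $\widetilde\Y$, the volume form defines a rational section $\mathrm{vol}$ of $K_{\widehat\Y/\Z}+\pi^*K_{\sG_\Z}$ whose divisor is exceptional over $\Y$. On $\V$, it is dual to a generator of $\Lambda^2(\mathfrak g/Ke)$.

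\begin{lemma}\label{lem:vol}
The form $\mathrm{vol}$ does not vanish along any divisor $\Delta$ of $\V$.
\end{lemma}

\begin{proof}
The class $K_{\sG_\Z}$ is pseudoeffective up to divisors of $\Z$ that are not dominated by a divisor of $\Y$. Indeed, it is the sum of the pseudoeffective class $K_{\sF_\Z}$ and the divisor of $\alpha$. The form $\alpha$ has no pole along a divisor dominated by one of $\Y$, since such a divisor is not invariant and the pullback of $\alpha$ is regular. So $K_{\sG_\Z}+N$ is pseudoeffective for some effective divisor $N$ whose preimage is exceptional over $\Y$.

By flattening, we may assume that every $\pi$-exceptional divisor of $\widehat\Y$ is exceptional over $\Y$. For $l\gg0$, the bundle $K_{\widehat\Y/\Z}\otimes\sL^l$ has a section on the generic fibre that does not vanish along $\Delta$. As $\sL$ is semiample, the direct images of the divisible powers of this bundle are weakly positive \cite[Theorem 1.1]{Fujino}. Let $A$ be ample on $\Z$. For rational $\varepsilon>0$ and suitable $m$, we thus obtain a rational section of $m(K_{\widehat\Y/\Z}+l\sL+\varepsilon\pi^*A)$ that has order zero along $\Delta$ and only exceptional poles.

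Multiply it by the pullback of a non-zero section of $m(K_{\sG_\Z}+N+\varepsilon A)$, and divide by $\mathrm{vol}^m$ and by the canonical section of $m\pi^*N$. The result is a rational section of $\sL^{ml}$ on $\Y$, with poles bounded by $2\varepsilon m$ times a fixed Cartier divisor. Its order along $\Delta$ is therefore at least $-C\varepsilon m$, with $C$ independent of $\varepsilon$. This order equals $-m\operatorname{ord}_\Delta(\mathrm{vol})$. Now let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:group}
The algebra $\mathfrak g$ is the Lie algebra of a connected commutative linear group $G\subset\operatorname{Aut}(\V,\sL)$. This group has an open orbit in $\V$, whose complement maps into $\B$.
\end{lemma}

\begin{proof}
Along a divisor of $\V$ that is not exceptional over $\Y$, the fields of a basis of $\mathfrak g$ are regular and independent. Let $\Delta$ be an exceptional divisor; it maps into $\B$ by Lemma~\ref{lem:lift}. By \eqref{eq:skew} and \eqref{eq:regular}, the function $\xi_\theta(\log s)$ is regular along $\Delta$ for each local trivialization $s$ on $\Y$. Choose coordinates $(x,y)$ at a general point of $\Delta=\{x=0\}$ in a general fibre, with $y$ pulled back from $\Y$. Then each $\xi_\theta(y)$ is regular.

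Suppose that some $\xi\in\mathfrak g$ has a pole of order $m>0$. Then $x^m\xi$ is regular and transverse to $\Delta$. After a change of coordinates, $\xi$ projects to $\partial_u$, where $u=x^{m+1}$. The fields that commute with it have coefficients independent of $u$. So $\mathrm{vol}=h(y)\,du\wedge dy$, which vanishes along $\Delta$, contrary to Lemma~\ref{lem:vol}.

Hence $\mathfrak g$ acts regularly on $(\V,\sL)$. Its algebraic hull is commutative and acts faithfully on the cone with an open orbit, so it has dimension three.
\end{proof}

Over a finite extension of $K$, we have $G\cong\Gm^{1+t}\times U$, with $U=\Ga^{2-t}$. Since $\mathfrak g=\sG_\Z^\vee$ at the generic point, the differential of a character of $G$ is a vector field in $\sG_\Z$, possibly multivalued. We call the $\C$-linear combinations of these fields \defn{weights}. At a general point of $\Z$, the space of weights maps isomorphically onto the annihilator of $\Lie U$. The form $\alpha$ is constant on each weight.

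\begin{lemma}\label{lem:weights}
After a finite \'etale cover of $\Yo$, the weights are single-valued, and each non-zero weight generates an abelian variety.
\end{lemma}

\begin{proof}
Let $\Y'\to\Y$ be the Galois cover on which the characters become defined. The differential of a character is $\xi\mapsto\xi(\log s)$, for a semi-invariant rational section $s$ of a power of $\sL$. A regular vertical vector field is tangent to every divisor $P\subset \Y$ that does not dominate $\Z$, so $\xi(\log s)$ is regular over $P$. Hence the weights are regular sections of the pullback of $\sG/\sA$ in codimension one.

The characters that are trivial on $e$ form a lattice of rank $t$. They span a subfoliation of $\sF_\Z$, since $\sF_\Z$ has rank two. The exterior product of a basis is a section of a line bundle which has degree $\le0$ by Lemma~\ref{lem:degree}, so it has no zeros in codimension one. Inertia groups act trivially on the fibres of a pulled-back bundle. They therefore act trivially on this lattice, and hence on all characters. By purity, $\Y'\to\Y$ is \'etale over $\Yo$, and we replace $\Y$ by $\Y'$.

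Now Lemma~\ref{lem:complete} shows that each weight generates an algebraic group of symmetries. This group has no linear part, by Proposition~\ref{prop:linear}.
\end{proof}

\subsection{The case of a torus}

\begin{lemma}\label{lem:torus}
We have $t=0$.
\end{lemma}

\begin{proof}
Suppose not, and choose a subgroup $\Gm\subset G$ that acts non-trivially on a general fibre. The complement of the affine open orbit is connected. It contains the two limit points of a general $\Gm$-orbit, at which $\Gm$ acts on $\sL$ with different characters. So $\Gm$ acts non-trivially on some curve in this complement. The group $U$ commutes with $\Gm$, so it acts trivially on this curve and on $\sL$ over it. Let $y$ be a general point of the curve, and let $p\in\B$ be its image.

For a connection field $X$ near $p$, the vector $d\pi(X)(y)$ annihilates $\Lie U$, by \eqref{eq:skew}. It is therefore the value of a unique weight $\zeta_X$. We claim that $\zeta_X=0$ if $X(p)=0$.

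Let $b$ be a holomorphic one-form on $\Z$. It pulls back to a holomorphic form on a functorial resolution of $\Y$, and $b(X)$ is a regular function near $p$. The field $X$ lifts to the resolution and to a relatively ample line bundle. By Borel's fixed point theorem, it has a zero in the fibre over $p$. Hence $b(\zeta_X)=b(X)(p)=0$. As $b$ is arbitrary, the claim follows from Lemma~\ref{lem:weights}.

Now $\zeta_X\ne0$ if $\alpha(X)=1$, so $X_s(p)$ is not in the image of $\sigma$. Also, $\zeta_X\neq0$ if $X=X_s-X_{s'}$ and $s/s'$ is a coordinate on the curve at $y$. So $\sigma$ has rank at least two at $p$. The connection fields thus span at least three dimensions at $p$, and they are all tangent to $\B$. This contradicts $\dim\B\le2$.
\end{proof}

\subsection{The unipotent case}

We now have $G=\Gm\times U$. Let $s$ be a $U$-invariant section of $\sL$ on $\V$. The weight $\zeta=d\pi(X_s)$ satisfies $\alpha(\zeta)=1$, and it generates an abelian variety $H$.

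We may choose the model $\Z$ to be $H$-equivariant. Indeed, start with any equivariant model. The field $\zeta$ is regular at each valuation induced by a divisor of $\Y$. If such a valuation is exceptional over the model, then $\zeta$ is tangent to it, so its centre is $H$-invariant and may be blown up. Call a prime divisor of $\Z$ \defn{vertical} if it is $H$-invariant, and \defn{horizontal} otherwise.

\begin{lemma}\label{lem:horizontal}
Over each horizontal divisor $D\subset\Z$, there is a divisor of $\widetilde\Y$ whose image meets $\Yo$.
\end{lemma}

\begin{proof}
Otherwise, all the divisors over $D$ are exceptional. The translates of $D$ cover $\Z$, so $D$ is not covered by rational curves tangent to $\sF_\Z$. Let $f$ be a local equation for $D$. By Lemma~\ref{lem:lift}, the function $X_{s'}(f)$ is regular over the generic point of $D$ wherever $s'\ne0$, and it vanishes on the special fibre.

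Take a $U$-fixed point $y$ of $\V$ over $\overline K$, and choose $s'\in \mathsf{H}^0(\Y,\sL)$ that does not vanish at a specialization of $y$ over $D$. At $y$ we have $d\pi(X_{s'})=\zeta$. So $\zeta(f)$ vanishes on $D$, and $D$ is vertical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lag}]
We construct a connection on $\sL$ along $\sF$, contradicting Lemma~\ref{lem:bott}.

Let $\theta_1,\theta_2$ be a basis of the rational forms on $\sG_\Z$ that annihilate $\zeta$. The open orbit is a trivial $U$-torsor, so it has coordinates $p_1,p_2$ with $\xi_{\theta_i}(p_j)=-\delta_{ij}$. Put $\lambda=\sum p_i\theta_i$. Then
$$
\Omega=d\log s\wedge\alpha+d\lambda+\Omega_0,
$$
where $\Omega_0$ is closed and annihilated by $\mathfrak g$. Hence $\Omega_0$ is a rational two-form on $\sG_\Z$.

Let $D=\{f=0\}$ be a prime divisor of $\Z$, and let $w$ be a divisorial valuation over it whose centre meets $\Yo$. Let $s'$ trivialize $\sL$ at this centre, and put $n_w=w(s/s')/w(f)$. The form
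$$
d\log(s/s')\wedge\alpha+d\lambda+\Omega_0
$$
is regular at the centre. Restrict it to a general multisection of $\pi$ that is transverse to the divisor $w$, and take the normalized trace of a branch along $w$. We find that $n_w\,d\log f\wedge\alpha+d\lambda_w+\Omega_0$ is regular along $D$, for some rational form $\lambda_w$ on $\sG_\Z$ that annihilates $\zeta$. So if $\tau$ is a regular $H$-invariant local section of $\sF_\Z$, then
\begin{equation}\label{eq:polar}
\Omega_0(\zeta,\tau)+\zeta\big(\lambda_w(\tau)\big)-n_w\,\tau(\log f)\quad\text{is regular along }D.
\end{equation}

By Lemma~\ref{lem:horizontal}, we may choose such a valuation $w$ for every horizontal $D$, with $n_w=0$ for almost all $D$. Let $F$ denote a multivalued local equation of the $\mathbb Q$-divisor $\sum n_wD$. The polar part of $\tau(\log F)$ does not depend on these choices. Indeed, $\zeta$ increases the order of a horizontal pole, so a simple horizontal pole is never the polar part of a $\zeta$-derivative.

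By the theorem of Nishi and Matsumura, $\Z$ has a finite \'etale equivariant cover $H\times\Z_1$. Let $O\subset\Z_1$ be a small polydisc, chosen so that no fibre $H\times\{o\}$ lies in a polar divisor under consideration. Suppose first that no vertical divisor over $O$ is a pole of $\Omega_0$. By \eqref{eq:polar}, the function
$$
\Omega_0(\zeta,\tau)-\tau(\log F)
$$
has no residues along the trajectories of $\zeta$. By Weierstrass preparation, it is locally of the form $\zeta(g_i)$, where $g_i$ is meromorphic with only horizontal poles. The functions $\zeta(g_i-g_j)$ are holomorphic, and therefore so are the differences $g_i-g_j$. They define a class in
$$
\mathsf{H}^1(H\times O,\sO)=\mathsf{H}^1(H,\sO)\otimes\sO(O).
$$
The first factor on the right is the space of antilinear forms on $\Lie H$. After correcting the $g_i$ by holomorphic functions, we obtain a meromorphic function $g$ on $\Lie H\times O$ whose additive periods are given by an antilinear form with coefficients in $\sO(O)$. Then
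$$
\psi(\tau)=\Omega_0(\zeta,\tau)-\zeta(g)
$$
is a meromorphic function on $H\times O$, and $\psi(\tau)-\tau(\log F)$ is holomorphic.

Two choices of $g$ differ by a holomorphic function with antilinear periods, and such a function is pulled back from $O$. So $\psi(\tau)$ does not depend on the choice. These functions therefore glue and descend to a meromorphic one-form $\psi$ on $\sF_\Z$, defined over a Zariski open subset of $\Z/H$.

Now let $P$ be a prime divisor of $\Y$ that dominates a vertical divisor $D=\{f=0\}$, and let $w$ be its valuation. Repeat the construction near a general $H$-orbit in $D$, replacing $\Omega_0(\zeta,\tau)$ by $\Omega_0(\zeta,\tau)+\zeta(\lambda_w(\tau))$ and $F$ by $Ff^{n_w}$. By \eqref{eq:polar}, there is again no vertical pole. By uniqueness, the result agrees with $\psi$ away from $D$. Hence $\psi-n_w\,d\log f$ is regular on $\sF_\Z$ along $D$. The same statement holds by construction when $D$ is horizontal.

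Define a connection along $\sF$ by $\nabla s=\pi^*\psi\otimes s$. In a local trivialization $s'$, its connection form is $\pi^*\psi-d\log(s/s')$. We have just seen that this form is regular along each divisor of $\Y$ that dominates a divisor of $\Z$. The other divisors of $\Y$ meet the open orbit, where $s$ does not vanish. So $\nabla$ is holomorphic outside a set of codimension two, and it extends to $\Yo$ by Hartogs' theorem.
\end{proof}

\section{Algebraic parts of rank one}\label{sec:one}

\begin{theorem}\label{thm:one}
The algebraic part of a thin stratum of rank four does not have rank one.
\end{theorem}

Suppose that $r=4$ and $a=1$. By Theorem~\ref{thm:zero}, we have $\deg\sA>0$. The positive part of the Harder--Narasimhan filtration of $\sF$ is a foliation with algebraic leaves, so it equals $\sA$. Since $\sF$ is self-dual, the filtration is $\sA\subset\sA^\perp\subset\sF$. The sheaf
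$$
\sS=(\sA^\perp/\sA)^{\vee\vee}
$$
is thus semistable of rank two, and the symplectic form trivializes its determinant. The bracket $\Lambda^2\sA^\perp\to\sF/\sA^\perp$ vanishes for reasons of slope. So $\sA^\perp$ is a foliation. It is pulled back from a purely transcendental foliation $\sS_\Z$, to which the symplectic form descends.

The sheaf $\sS$ has a partial connection along $\sA$, whose flat sections come from $\Z$; we call them \defn{basic}. If $\sU\subset\sS$ is a hermitian flat bundle on $\Yo$, then its parallel sections are basic. Indeed, the two connections differ by a map $\sU\otimes\sA\to\sS$, which vanishes for reasons of slope.

\begin{lemma}\label{lem:fibration}
After a finite \'etale cover of $\Yo$, there is a morphism $f$ on $\Yo$, constant on the leaves of $\sA^\perp$, such that $\sS$ has a non-zero basic section on each component of a general fibre.
\end{lemma}

\begin{proof}
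Suppose first that, on some such cover, $\sS$ has an invertible subsheaf $\sU$ of degree zero. Its preimage in $\sA^\perp$ has determinant of positive degree, so it is involutive. By Lemma~\ref{lem:degree}, $\sU$ is hermitian flat. Let $f$ be the Albanese morphism of $\Yo$. A one-form pulled back by $f$ vanishes on $\sA$, since $\deg\sA>0$, so it gives a section of $\sS^\vee\cong\sS$. If one of these sections is non-zero, we replace $f$ by a constant map. Otherwise, $f$ is constant along $\sA^\perp$. The monodromy of $\sU$ is torsion on the fibres, and it becomes trivial on them after a finite cover.

In the remaining case, $\sS$ is stable with algebraic holonomy group $\mathrm{SL}_2$, and all of its reflexive symmetric powers are stable \cite{BK}. Since $\sS_\Z$ is not algebraically integrable, its dual is pseudoeffective \cite[Proposition 8.4]{Druel}, and so is $\sS^\vee$. H\"oring and Peternell \cite[Theorem 1.1]{HP} proved that a reflexive sheaf of degree zero with these two properties, on a normal projective variety that is smooth in codimension two, satisfies $c_2\cdot\sL^{\dim\Y-2}=0$. So $\sS$ is hermitian flat on general complete intersection surfaces of high degree, by Donaldson's theorem.

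These surfaces have the same fundamental group as $\Yo$ \cite[II.1.2]{GM}. The resulting representation does not depend on the surface, since a unitary representation is determined by the holomorphic bundle that it induces on a complete intersection curve. The associated flat bundle on $\Yo$ thus agrees with $\sS$ on curves of arbitrarily high degree. By the Enriques--Severi--Zariski lemma, it is isomorphic to $\sS$. Its monodromy group is Zariski dense in $\mathrm{SL}_2$, and we may assume that this group is torsion-free.

We now use the theorem of Corlette and Simpson \cite{CS}, in the form proved in \cite[Theorem A]{LPT}. It says that such a representation factors projectively through a morphism $f$ to an orbicurve or to a polydisc Shimura orbifold. In particular, $\sS$ is trivial on the components of a general fibre. The target is uniformized by a product of discs. Each non-constant component of the lifted map gives a line bundle mapping to $\Omega^1_{\Yo}$, and the Poincar\'e metric shows that it has positive degree. Its map to $(\sA^\perp)^\vee$ therefore vanishes, so $f$ is constant along $\sA^\perp$.
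\end{proof}

Let $\Y_1$ be the normalized closure of a component of a very general fibre of $f$, and let $\Z_1$ be a smooth projective model of its space of $\sA$-leaves. The leaves of $\sA^\perp$ are not algebraic, so $\dim\Y_1\ge4$. Hence the preimage of $\B$ has codimension at least two in $\Y_1$. The same is true of the singular loci of our foliations.

It follows that a basic section of $\sS$ on the fibre lifts locally to a vector field on $\Y_1$ in codimension one. By Lemma~\ref{lem:complete}, it generates an algebraic group on $\Z_1$. For example, a holomorphic one-form $b$ on $\Z_1$ gives such a section $\zeta_b$, through the isomorphism $\sS^\vee\cong\sS$.

\begin{lemma}\label{lem:isotropic}
We have $b'(\zeta_b)=0$ for all holomorphic one-forms $b,b'$ on $\Z_1$.
\end{lemma}

\begin{proof}
The function $c=b'(\zeta_b)$ is regular on $\Y_1$ in codimension one, so it is constant. Put $\phi=b\wedge b'$ and $n=\dim\Y_1$. At a general point of $\Y_1$, write $\sigma=u\wedge v+\xi\wedge\tau$, where $\xi$ spans $\sA$ and $u,v\in\sA^\perp$. The vectors $u,v,\xi$ are tangent to $\Y_1$, and $\iota_\xi\phi=0$. For any $(n,0)$-covector $\Xi$ on $\Y$, the form $\phi\wedge\iota_\xi\iota_\tau\Xi$ is the contraction by $\xi$ of a form of degree $n+1$, so it vanishes on $\Y_1$. Consequently,
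$$
(\phi\wedge\iota_\sigma\omega^n)|_{\Y_1}=\pm c\,\omega^n|_{\Y_1}.
$$

Let $X$ be the projection to $\Y$ of $\xi_\vartheta$, where $\vartheta$ is the Chern connection form. Locally on $\Y$, it is a smooth combination of connection fields. Its derivative $\dbar X$ is a non-zero constant multiple of $\sigma^\sharp(\omega)$. So $\iota_\sigma\omega^n$ is a constant multiple of $\dbar(\iota_X\omega)\wedge\omega^{n-2}$. The forms $\phi$ and $\iota_X\omega$ are smooth on a resolution of $\Y_1$. Stokes' theorem now gives $c\int_{\Y_1}\omega^n=0$, so $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $\zeta$ be the section given by Lemma~\ref{lem:fibration}. If the group that it generates is not linear, then $b(\zeta)\ne0$ for some holomorphic one-form $b$ on $\Z_1$. In that case $\zeta_b\ne0$, and $\zeta_b$ generates a linear group by Lemma~\ref{lem:isotropic}.

So $\Z_1$ always carries a non-zero vector field that is tangent to $\sF_\Z$ and generates a linear group. As the fibre is very general, the same is true of the geometric generic fibre. The field is then defined on a generically finite cover of $\Z$. Corollary~\ref{cor:linear} gives $\dim\B\ge3$, a contradiction.
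\end{proof}

\section{Fano manifolds}\label{sec:fano}

\begin{theorem}\label{thm:strata}
There is no thin stratum of rank two or four.
\end{theorem}

\begin{proof}
If $a=0$ or $a=r$, then $\deg\sA=0$, contrary to Theorem~\ref{thm:zero}. If $a=r-1$, then $\dim\B\ge r-1$ by Proposition~\ref{prop:fixed}. This settles the case $r=2$.

For $r=4$, the case $a=1$ is excluded by Theorem~\ref{thm:one}. If $a=2$, then $\sA$ is not Lagrangian, by Theorem~\ref{thm:lag}. So $\sigma$ projects to a non-zero section of $\det(\sF/\sA)$. Hence $\deg\sA\le0$, which again contradicts Theorem~\ref{thm:zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:reduce} and Theorem~\ref{thm:strata}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nine}]
Let $n=\dim\X\le9$. For $k\ge2$ we have $n\le2k+5$, so the conjecture holds for $\D{2k}$ by Theorem~\ref{thm:known}. In particular, $\dim\D{4}\ge\min(n,5)$. By Theorem~\ref{thm:main}, either $\D{2}=\D{4}$ or $\dim\D{2}\ge3$. Thus $\dim\D{2}\ge\min(n,3)$. In the same way, $\dim\D{0}\ge\min(n,1)$.
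\end{proof}

\begin{remark}
Theorem~\ref{thm:zero} holds in every rank. So any counterexample to Bondal's conjecture contains a Poisson subvariety, of rank at least six, whose symplectic foliation is destabilized by its algebraic part.\qed
\end{remark}

\end{document}
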